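\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}\newcommand{\A}{\mathbb A}\newcommand{\G}{\mathbb G}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}\newcommand{\M}{\mathsf M}\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Sha}{Sha}\DeclareMathOperator{\Hom}{Hom}
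\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\inv}{inv}

\begin{document}

\title{Brauer groups and points of odd degree on K3 surfaces of degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assuming that Tate--Shafarevich groups of abelian varieties are finite, we prove that the Brauer--Manin obstruction is the only obstruction to the existence of a zero-cycle of degree one on a K3 surface of degree two and odd geometric Picard rank over a number field. This includes every such surface of Picard rank one, with no hypothesis on its Brauer group, its Galois representations or its reduction. The main step is a Hasse principle for the third unramified cohomology of double planes, which we prove using orthogonal bundles and quadratic twists of Prym varieties.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective geometrically integral variety over a number field $k$, and write $X_v$ for its base change to a completion $k_v$. A family $(z_v)$ of local zero-cycles is \textsf{orthogonal} to $\alpha\in\Br(X)$ if $\sum_v\inv_v\alpha(z_v)=0$. Families that come from a global cycle are orthogonal to every class. A conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito \cite{CTS,KS,CT} predicts a converse: if some family of local cycles of degree one is orthogonal to $\Br(X)$, then $X$ has a zero-cycle of degree one. Even for curves, the known proof assumes that the Tate--Shafarevich group of the Jacobian is finite \cite{Saito}. Most other known cases are built from rationally connected varieties \cite{Sal,HW}.

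On K3 surfaces of degree two and Picard rank one, much work has gone into producing obstructions. The three types of $2$-torsion Brauer classes found by van Geemen \cite{vG} were put to arithmetic use by Hassett, V\'arilly-Alvarado and Varilly \cite{HVV,HV} and by McKinnie, Sawon, Tanimoto and V\'arilly-Alvarado \cite{MSTV}; classes of order three followed in \cite{BV}. Behind these examples is the question of whether the Brauer group accounts for all failures of the local-global principle. Skorobogatov conjectured that it does for rational points, and Ieronymou \cite{Ier} showed that this would imply the statement for zero-cycles.

Positive results have come from Swinnerton-Dyer's method. It applies to certain pencils of genus one curves \cite{CSS} and to Kummer surfaces \cite{SSD,HS,Mor}, under hypotheses on Galois actions and on Tate--Shafarevich groups. The result closest to ours is due to Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CScS}, who twist two hyperelliptic curves simultaneously to find zero-cycles of degree one on surfaces $y^2=f_1(x_1)f_2(x_2)$. To our knowledge, none of these methods reaches K3 surfaces of Picard rank one.

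\medskip
\emph{Throughout the paper we assume that Tate--Shafarevich groups of abelian varieties over number fields are finite.} Only their $2$-primary and $3$-primary parts are used.

\medskip
\noindent{\bf Sufficiency of the Brauer--Manin obstruction.}
We write $A\{2\}$ for the $2$-primary torsion of a group $A$.

\begin{thm}\label{main}
Let $X$ be the K3 surface $y^2=f(x_0,x_1,x_2)$, where $f$ defines a smooth sextic over a number field $k$. Suppose that the geometric Picard rank of $X$ is odd. Let $(z_v)$ be a family of local zero-cycles of degree one that is orthogonal to $\Br(X)\{2\}$. Then $X$ has a zero-cycle $z$ of degree one; equivalently, $X$ has a closed point of odd degree.

If the geometric Picard rank is one, then for every $n$ and every finite set $S$ of places we may choose $z$ with $z=z_v$ in $\CH_0(X_v)/2^n$ for all $v\in S$.
\end{thm}

In particular, if $\Br(X)\{2\}$ consists of constant classes, then points of odd degree on $X$ satisfy the Hasse principle.

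\medskip
\noindent{\bf A Hasse principle in degree three.}
For rational surfaces, Colliot-Th\'el\`ene and Sansuc related their conjecture to a local-global principle in cohomological degree three; see \cite{CTS} and \cite[\S8]{CTK}. We prove such a principle for double planes of any degree. The degree of a curve on a double plane is its intersection number with the pullback of a line.

\begin{thm}\label{lgp}
Let $X$ be the double plane $y^2=f(x_0,x_1,x_2)$ over a number field, where $f$ defines a smooth curve of degree $2m\geq6$. Suppose that every $X_v$ has a zero-cycle of degree one and that every curve on $X$ has even degree. Then the map
\[
H^3_\nr(X,\Q_2/\Z_2(2))\longrightarrow\prod_vH^3_\nr(X_v,\Q_2/\Z_2(2))
\]
is injective.
\end{thm}

\noindent{\bf Twisting without a fibration.}
A surface of Picard rank one has no fibration to which descent could be applied, so we have to construct the abelian varieties that we twist. In Section~\ref{s:forms} we represent a locally trivial class $\omega$ by a locally trivial Brauer class $\sigma$ on a plane curve $\Gamma$. In Section~\ref{s:vanishing} we deform this representation to a family of curves in $\Gamma\times\Gamma$. The family is parametrized by a curve $D$, on which the exchange of the two factors acts. We then find a single quadratic twist that kills $\sigma$ and for which the twist of $D$ still has a suitable divisor of degree one; this forces $\omega=0$. The required Selmer group computation, in Section~\ref{s:twists}, adapts the technique of Mazur and Rubin \cite{MR} and of Harpaz and Skorobogatov \cite{HS} to Prym varieties. Theorem~\ref{main} is deduced in Section~\ref{s:K3}.

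\section{Brauer classes on curves in the plane}

\subsection{Set-up}

Let $\pi\colon X\to\PP^2$ be a double plane with smooth branch curve $B=\{f=0\}$ of degree $2m\geq 6$. Let $\A^2$ be the complement of a line transversal to $B$, and put $X^\circ=\pi^{-1}(\A^2)$. An \textsf{odd extension} is a finite extension of odd degree. We always impose Hilbert irreducibility by congruence conditions at large auxiliary places, so that it is compatible with weak and strong approximation.

For a field $F\supseteq k$, write $H^n(F)=H^n(F,\Q_2/\Z_2(n-1))$. Let $\M^n(F)$ be the group of classes in $H^n(F(X))$ that are unramified on $X^\circ_F$, modulo the image of $H^n(F)$. These groups form a cycle module. We use two general properties of cycle modules \cite{Rost,Mer}.
\begin{enumerate}
\item[(R1)] If $Y$ is smooth and $\alpha\in\M^3(k(Y))$ has no residues on $Y$, then $\alpha$ has a value in $\M^3(F)$ at each $F$-point of $Y$, compatibly with specialization. Using corestriction, it has a value on each zero-cycle.
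\item[(R2)] If moreover $Y$ is a curve, and the function $g$ equals $1$ at its points at infinity, then $\alpha(\operatorname{div}g)=0$.
\end{enumerate}

\begin{lem}\label{regular}
Let $Y$ be smooth and geometrically integral. If $\alpha\in\M^3(k(Y))$ dies over $k'(Y)$ for some regular extension $k'/k$, then $\alpha$ has no residues on $Y$.
\end{lem}

\begin{proof}
It suffices to show that $\M^2(\kappa)\to\M^2(\kappa')$ is injective when $\kappa'/\kappa$ is regular. Geometrically, $X^\circ$ has only constant units, and its Picard group does not depend on the algebraically closed ground field. Thus $\M^2(\kappa)$ is an extension of a subgroup of $\Br(X^\circ_{\bar\kappa})$ by a subgroup of $H^1(\kappa,\Pic X^\circ_{\bar\kappa})$. Both groups inject into their analogues over $\kappa'$.
\end{proof}

\subsection{Admissible triples}

An \textsf{admissible triple} over $F$ consists of a smooth projective curve $\Gamma$, a map $h\colon\Gamma\to\PP^2_F$ whose image is not contained in $B$, and a class $\sigma\in\Br(\Gamma)[2]$ that is split by $F(\Gamma)(\sqrt{h^*f})$. The pushforward $h_*\sigma$ is a cocycle in the Gersten complex of $\A^2_F$. By homotopy invariance, it is the family of residues of a class $\rho\in H^3(F(\A^2))$, which is unique modulo $H^3(F)$. Since $\sigma$ is split by the double cover, $\pi^*\rho$ is unramified on $X^\circ_F$. We obtain a class
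\[
\omega(\Gamma,h,\sigma)=\pi^*\rho\in\M^3(F)[2].
\]
For a plane curve we omit $h$.

\begin{lem}\label{special}
Let $O$ be the local ring of a divisor on a smooth $k$-variety, or its henselization. Suppose that an admissible triple over the fraction field extends to a regular proper flat $O$-curve, with its map to $\PP^2$ and its Brauer class. Let $\sum m_iE_i$ be the special fibre. Then $\omega(\Gamma,h,\sigma)$ has no residue, and it specializes to $\pi^*\rho_0$, where $\rho_0$ has residues $\sum m_ih_*(\sigma|_{E_i})$.
\end{lem}

\begin{proof}
The residues of $\rho$ on the horizontal divisors of $\A^2_O$ already form a cocycle. Its residue along the special fibre is therefore unramified, and hence constant. For the second assertion, apply the relation $\partial\circ\partial=0$ to the cup product of $\rho$ with a uniformizer.
\end{proof}

In particular, for a family of admissible triples over a smooth base, the value of the generic class at any point is the class of the fibre.

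We also recall Lichtenbaum's theorem \cite{Lic}, due to Witt over $\mathbb R$: a Brauer class on a smooth projective curve over a local field is zero if it vanishes at every closed point. By Riemann--Roch, it is enough to test points whose degree is bounded in terms of the genus and degree of the curve. These lie in finitely many extensions of the local field, so triviality of the class is an open condition in smooth families. Moreover, a class that extends to a proper model over the ring of integers is trivial.

\section{Orthogonal bundles and Lagrangians}\label{s:forms}

Let $X$ be as in Theorem~\ref{lgp}. It suffices to treat a locally trivial class $\omega$ killed by $2$, that is, a class in $H^3_\nr(X,\Z/2)$. Odd extensions preserve the hypotheses and do not kill nonzero $2$-primary classes. We may thus assume that $k$ has a complex place and that $X(k_v)\neq\emptyset$ for all $v$. This section is devoted to the following statement.

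\begin{prp}\label{curve}
After an odd extension of $k$, there exist a smooth plane curve $\Gamma$ of odd degree at least $7$, transversal to $B$, and an everywhere locally trivial class $\sigma\in\Br(\Gamma)[2]$, split by $\pi^{-1}(\Gamma)$, such that $\omega=\omega(\Gamma,\sigma)$ in $\M^3(k)$.
\end{prp}

\subsection{A locally hyperbolic form}

We identify $I^n/I^{n+1}$ with $H^n(-,\Z/2)$, where $I$ is the fundamental ideal of the Witt ring.

\begin{lem}\label{bundle}
There is a vector bundle $\cQ$ on $X$ with a nondegenerate $\cO(1)$-valued symmetric form $q$, whose generic Witt class lies in $I^3$, has invariant $\omega$, and vanishes over every $k_v(X)$.
\end{lem}

\begin{proof}
Consider the Kato complex with coefficients $\Z/2$,
\[
H^4(k(X),\Z/2)\to\bigoplus_CH^3(k(C),\Z/2)\to\bigoplus_xH^2(k(x),\Z/2).
\]
By \cite{Jan,KeS}, its homology at the first two terms maps isomorphically onto the direct sum of the corresponding groups for the $X_v$.

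Lift $\omega$ to $\mathfrak q\in I^3(k(X))$. The second residues of $\mathfrak q$ lie in $I^3$ and define a cycle in the middle term. This cycle is locally a boundary, because $\mathfrak q_v\in I^4$. After changing $\mathfrak q$ by an element of $I^4$, we may therefore assume that the cycle is zero. The invariants of the $\mathfrak q_v$ in degree four are then unramified, and a second change makes them all zero.

Now $\mathfrak q_v\in I^5$ for all $v$, so $\mathfrak q_v=0$ unless $v$ is real, and the signature of $\mathfrak q$ is divisible by $32$. The stability index of $k(X)$ is at most $4$ \cite{Bro}, so an element of $I^5(k(X))$ has the same signature. Subtracting it, we get $\mathfrak q_v=0$ for all $v$.

For a curve $C$ over a number field, $I^3(k(C))$ injects into the product of its local analogues \cite{Kato,AEJ}. So all second residues of $\mathfrak q$ vanish. The first residues then lie in $I^3$, and they vanish too. By purity for Witt groups of regular surfaces \cite{BW}, $\mathfrak q$ extends to $X$ with values in any prescribed line bundle.
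\end{proof}

By a \textsf{Lagrangian} we mean a totally isotropic subbundle of half rank, and we write $\mathbb H(\cE)=\cE\oplus\cE^*$ for the hyperbolic form. Duals are taken with values in the line bundle of the form at hand. We need the following fact:
\begin{quote}
On $X$ or $\PP^2$, a generically hyperbolic form acquires a Lagrangian after adding $\mathbb H(\cE)$ for a suitable sum $\cE$ of line bundles $\cO(j)$.
\end{quote}
Indeed, the Witt group of a regular surface injects into that of its function field \cite{BW}, so this holds for some vector bundle $\cE_0$. A surjection $\cE\to\cE_0$ exhibits $\mathbb H(\cE_0)$ as the reduction of $\mathbb H(\cE)$ by an isotropic subbundle, and Lagrangians lift from a reduction.

On $\cP=\pi_*\cQ$, write $q=b_0+yb$, where $b_0$ and $b$ are forms on $\PP^2$. The transfer $b$ is nondegenerate. Its generic Witt class is unramified on $\A^2$, hence constant, and it is locally trivial, hence zero. After enlarging $\cQ$, we may fix a Lagrangian $\cL_0$ of $(\cP,b)$.

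Let $r$ be the rank of $\cQ$; it is even. At a point of $B$ the operator $y$ has square zero, and $y\cP$ is a Lagrangian subspace of the fibre. The bundle $\pi_*\mathbb H(\cO_X)$ has Lagrangians in both families. Adding $\mathbb H(\cO_X)$ to $\cQ$, we can thus arrange that
\begin{equation}\label{parity}
\dim(\cL_0\cap y\cP)+r/2\quad\text{is odd along }B.
\end{equation}

Choose a finite set $S$ of places, containing those above $2$ and $\infty$, such that $\cO_S$ is principal and all these data have good models over $\cO_S$. Enlarge $\cQ$ once more by some $\mathbb H(\cE)$, and $\cL_0$ by $\pi_*\cE$, so that $\cQ$ has a Lagrangian over $X_v$ for each $v\in S$. This affects neither $S$ nor \eqref{parity}.

\subsection{A family of Lagrangians}

Fix a large integer $n\equiv r/2\bmod2$, and then a large integer $a$. Put
\[
\cE=\cO_X(-a)^n,\qquad\cF=\pi_*\cE,\qquad\cQ'=\cQ\perp\mathbb H(\cE),\qquad N=r+2n.
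\]
Then $\pi_*\cQ'=\cP\oplus\cF\oplus\cF^*$, and $4$ divides $N$. Let $\mathbf T$ be the affine space over $\cO_S$ of pairs $t=(\phi,A)$, where $\phi\colon\cF\to\cP$ is arbitrary and $A\colon\cF\to\cF^*$ is alternating. As $a$ is large, the value of $t$ at any one point can be prescribed freely. The vectors
\begin{equation}\label{eichler}
\bigl(l+\phi e,\ e,\ -\phi^*l-\tfrac12\phi^*\phi e+Ae\bigr),\qquad l\in\cL_0,\ e\in\cF,
\end{equation}
form a Lagrangian $\cL_t$ of $\pi_*\cQ'$. The restriction of $q$ to $\cL_t$ is therefore a form $q_t$ of rank $N$ defined on $\PP^2$. The natural map $\Theta\colon\pi^*\cL_t\to\cQ'$ pulls $q$ back to $\pi^*q_t$.

We will use the following observation about a single fibre twice.
\begin{quote}
$(*)$ Fix $\phi$. Let $Z$ be a Lagrangian subspace that contains no nonzero vector $(l,0,-\phi^*l)$ with $l\in\cL_0$, and suppose that $\dim(\cL_t\cap Z)$ is odd. Then this dimension is $1$, except for $A$ in a locus of codimension at least $3$.
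\end{quote}
To see this, reduce by the isotropic subspace of the vectors $(l,0,-\phi^*l)$. The intersection is unchanged, and the reduction of $\cL_t$ runs over an open cell of an orthogonal Grassmannian. There the Schubert condition $\dim\geq3$ has codimension $3$.

\begin{lem}\label{corank}
\begin{enumerate}
\item[(i)] The closed set of $t$ for which $q_t$ has corank at least $3$ somewhere on $\PP^2$ has codimension at least $2$ in every fibre of $\mathbf T$ over $\cO_S$.
\item[(ii)] For general $t$ we have $\det\Theta=yG$, where $\Gamma=\{G=0\}$ is a smooth plane curve transversal to $B$. Its degree tends to infinity with $a$.
\end{enumerate}
\end{lem}

\begin{proof}
At a geometric point off $B$, the fibre of $\pi_*\cQ'$ is the orthogonal sum of the two fibres $\cQ'_1$ and $\cQ_2'$ of $\cQ'$ above it. The Lagrangian $\cL_t$ meets both in the same dimension $c$, and its projection to $\cQ'_2$ is $(\cL_t\cap\cQ_2')^\perp$. Hence $q_t$ has corank $2c$.

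The space $\cL_t\cap\cQ_1'$, which is the kernel of $\Theta$ at the second point, is cut out in $\cL_0\oplus\cE_1$ by $r+n$ equations. Discard those $\phi$ for which $\phi^*\colon\cL_0\to\cE_2^*$ is not injective; they have codimension $n-r+1$. Then no nonzero solution lies in $\cL_0$. For a $c$-dimensional subspace meeting $\cL_0$ trivially, the equations impose $c(r+n)$ independent conditions, first on $\phi$ and then on $A$. So the locus $c\geq2$ has codimension at least $4$, and $\det\Theta=0$ is smooth where $c=1$.

At a point of $B$, write $\cL_t\cap y\pi_*\cQ'=yU$, with $U$ a subspace of the fibre of $\cQ'$. The image of $\Theta$ is $U^\perp$, so $q_t$ has corank $\dim U+\dim(U\cap U^\perp)$. By \eqref{parity} and the choice of $n$, the dimension of $U$ is odd. Discard those $\phi$ for which $\cL_0\to\cF^*/y\cF^*$ is not injective. By $(*)$, we have $\dim U=1$ outside codimension $3$. Thus the locus of corank at least $3$ has codimension at least $4$ in $\PP^2\times\mathbf T$, which proves (i).

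Where $U=\langle u\rangle$, the bundle $\cL_t$ has a local basis $yu,l_2,\dots,l_N$, with the $l_i$ spanning $u^\perp$ modulo $y$. So $\det\Theta/y$ restricts on $B$ to a unit times $q(u,u)$. Let $e=y\tilde e\neq0$ be the $\cF$-component of $yu$. Add to $A$ an alternating form $A'$ that vanishes on $y\cF\times y\cF$. The pair $(l,e)$ still gives a vector of the intersection, while $q(u,u)$ changes by $2A'(e,\tilde e)$. So $q(u,u)=0$ is a smooth hypersurface.

In particular $\det\Theta$ vanishes simply on the ramification curve for general $t$. Its square is a constant multiple of $\det q_t$, which is defined on $\PP^2$. Hence $\det\Theta=yG$ for a form $G$ on $\PP^2$. Generic smoothness gives the assertions on $\Gamma$, and $\deg G-2na$ does not depend on $a$.
\end{proof}

For general $t$, the quotient of $q_t|_\Gamma$ by its radical is a nondegenerate form $\bar q_t$ of rank $N-2$ on $\Gamma$.

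\begin{lem}\label{clifford}
The degree of $\Gamma$ is odd, and $\bar q_t$ has trivial discriminant. Its Clifford invariant $\sigma\in\Br(\Gamma)$ is split by $\pi^{-1}(\Gamma)$, and $\omega=\omega(\Gamma,\sigma)$.
\end{lem}

\begin{proof}
Regard $q_t$ and $f$ as a form and a function over $k(\A^2)$. Over $k(X)$ the form $q_t$ becomes $\mathfrak q\in I^3$, and its determinant vanishes simply on $B$. Its discriminant is therefore $f$. The Clifford invariant of $q_t-\langle1,-f\rangle$ is split by $\sqrt f$, so it is a symbol $(f,g)$. Thus
\[
q_t-\langle g,-fg\rangle\in I^3.
\]
The invariant $\rho$ of this class satisfies $\pi^*\rho=\omega$.

Residues of a class in $I^3$ lie in $I^2$, so they vanish when they have rank at most two. Hence $\rho$ is unramified on $\A^2\setminus\Gamma$. For the same reason, if $g$ has odd order along a curve of $\A^2$ other than $\Gamma$ and $B$, then $f$ is a square on that curve. Such a curve lifts to $X$, so its degree is even. On the line at infinity $f$ is not a square, and the \emph{first} residue of the $\cO(1)$-valued form $q_t$ is zero. So $g$ has odd order there. Since $\operatorname{div}g$ has degree zero, both $\deg\Gamma$ and the order of $g$ along $\Gamma$ are odd.

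The first residue of $q_t-\langle g,-fg\rangle$ along $\Gamma$ is consequently $\bar q_t$. The two residues of a class in $I^3$ have the same Clifford invariant, so the residue of $\rho$ is $\sigma$. It is split by $\sqrt f$ because $\pi^*\rho$ is unramified.
\end{proof}

\subsection{Local triviality}

\begin{lem}\label{local}
Let $K$ be a finite extension of $k_v$, with $v\in S$. There is a nonempty open subset of $\mathbf T(K)$ whose general members have $\sigma=0$.
\end{lem}

\begin{proof}
We construct a special point $t_0\in\mathbf T(k_v)$. Let $\cM$ be a Lagrangian of $\cQ$ over $X_v$. By \eqref{parity}, $\cL_0\cap\pi_*\cM$ has odd dimension at every point. Write $\cE=\cE_0\oplus\cI\oplus\cJ$ as a sum of powers of $\cO(-a)$, where $\cE_0$ has rank $r$ and $\cI$ has rank $i=N/4-1$.

First apply the construction \eqref{eichler} with $\cE_0$ in place of $\cE$ and with general parameters. We obtain a Lagrangian $\cL_1$ of $\pi_*\cQ_1$, where $\cQ_1=\cQ\perp\mathbb H(\cE_0)$. Put $\cM_1=\cM\oplus\cE_0$. By $(*)$, the intersection $\ell=\cL_1\cap\pi_*\cM_1$ has dimension one at every point.

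Next apply \eqref{eichler} to $(\cQ_1,\cL_1)$ and $\cI\oplus\cJ$, with parameters that are general subject to
\[
\phi(\pi_*\cI)\subseteq\pi_*\cM_1,\qquad A(\pi_*\cI,\pi_*\cI)=0.
\]
The result is $\cL_{t_0}$ for some $t_0$. Indeed, our family is the orbit of $\cL_0\oplus\cF$ under the isometries that preserve $\cF^*$ and act trivially on $(\cF^*)^\perp/\cF^*$, and both steps apply such an isometry.

Consider the Lagrangian $\cM'=\cM_1\oplus\cI\oplus\cJ^*$ of $\cQ'$. By \eqref{eichler}, the intersection $\cK=\cL_{t_0}\cap\pi_*\cM'$ is given at every point by $l\in\ell$ and $e\in\pi_*\cI$. It is a subbundle of rank $N/2-1$ on which $q_{t_0}$ vanishes.

Let $Z\subset X_v$ be the locus where $\pi^*\cK\to\cM'$ is not injective. The kernel of $\pi^*\pi_*\cI\to\cI$ is isomorphic to $\cI(-m)$, so $Z$ is the degeneracy locus of a map
\[
\pi^*\ell\oplus\cI(-m)\longrightarrow\cM_1\oplus\cJ^*
\]
between bundles of ranks $i+1$ and $i+2$. The general choice of $\phi|_{\pi_*\cJ}$ makes $\pi^*\ell\to\cJ^*$ nowhere zero. The map on $\cI(-m)$ can be prescribed freely, using $\phi|_{\pi_*\cI}$ and $A(\pi_*\cI,\pi_*\cJ)$, because $\operatorname{Ext}^1(\cI,\cM_1\oplus\cJ^*)=0$. Its values at two distinct points are independent, since $\cO_X(m)$ is very ample. Degeneracy is a condition of codimension two. So $Z$ is finite, misses the ramification curve, and contains no fibre of $\pi$.

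Let $K'$ be a finite extension of $K$. Call $p\in\PP^2(K')$ \emph{split} if $f(p)$ is a nonzero square. Every point of $\pi(Z)$ is split, since exactly one of its two preimages lies in $Z$. Suppose that $p$ is not split. If $u\in\cK(p)$ lies in the radical of $q_{t_0}(p)$, then $yu$ is $b$-orthogonal to $\cL_{t_0}$, so $yu\in\cL_{t_0}\cap\pi_*\cM'=\cK(p)$. Since $\pi^*\cK\to\cM'$ is injective above $p$, this forces $u=0$. Therefore $q_{t_0}(p)$ contains a hyperbolic subspace of dimension $N-2$.

The nonsplit points form a compact set. So for $t$ close to $t_0$, the same conclusion holds at all nonsplit points of bounded degree over $K$. At such a point of $\Gamma$ the form $\bar q_t$ is hyperbolic, and $\sigma$ vanishes. It also vanishes at the split points, by Lemma~\ref{clifford}. Lichtenbaum's theorem gives $\sigma=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{curve}]
Let $\mathbf T'$ be the complement of the closed set in Lemma~\ref{corank}(i). It has an $\cO_v$-point for almost all $v$. After an odd extension that enlarges finitely many residue fields, it has one for all $v\notin S$. The complement of a closed set of codimension two in affine space satisfies strong approximation away from any one place, by Ekedahl's sieve \cite{Eke}. Omitting a complex place, we find a general $t\in\mathbf T'(\cO_S)$ that lies in the open sets of Lemma~\ref{local} at the other places of $S$.

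If $v\notin S$, then at each closed point of $\Gamma_v$ the form $q_t$ has rank $N-2$, and so does its reduction. Hence $\bar q_t$ is unimodular there, and its Clifford invariant vanishes. Thus $\sigma$ is trivial at all places.
\end{proof}

\section{Simultaneous quadratic twists}\label{s:twists}

\subsection{Set-up}\label{ss:twist}

We consider two curves over a number field $k$.

The first is a smooth plane curve $\Gamma$ of odd degree at least $7$, with Jacobian $J$ and a nonzero class $x\in\Sel_2(J)$. It has a rational theta characteristic, so the Galois group acts on $J[2]$ through an orthogonal group $O(J[2])$.

The second is a double cover $D\to D_0$ with $s\geq6$ branch points, together with a divisor $h$ of degree one on $D_0$. We assume that every $D_v$ has a divisor whose norm is linearly equivalent to $h$. We also assume that $D_0$ is $\PP^1$, or else has genus at least $5$ and a rational theta characteristic. Let $J_0$ be the Jacobian of $D_0$ and let $P$ be the Prym variety. Let $\tilde R$ be the group of subsets of the branch locus modulo complementation, and let $R\subset\tilde R$ consist of the even subsets. There is an exact sequence
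\[
0\to J_0[2]\to P[2]\to R\to0.
\]
The divisor classes on $D$ with norm $h$ form a torsor under $P$. Those fixed by the involution define a class $\eta\in H^1(k,P[2])$, whose image $\bar\eta\in H^1(k,R)$ is the class of the extension $\tilde R$.

We make two assumptions on the Galois action. When $D_0=\PP^1$, ignore everything that concerns $J_0[2]$.
\begin{enumerate}
\item[(G1)] The image on $J[2]\oplus J_0[2]\oplus R$ is the full product $\mathcal G=O(J[2])\times O(J_0[2])\times\mathfrak S_s$.
\item[(G2)] If $J_0\neq0$, the action on $P[2]$ does not factor through $\mathcal G$.
\end{enumerate}
The letter $V$ will denote one of $J[2]$, $J_0[2]$ and $R$. These $\mathcal G$-modules are absolutely simple. We have $H^1(\mathcal G,V)=0$ for the first two \cite{Pol}, and $H^1(\mathcal G,R)=\langle\bar\eta\rangle$ \cite{Mor}. Each factor of $\mathcal G$ has a unique nontrivial quadratic character $\epsilon_V$. For the orthogonal groups, $\epsilon_V(g)=\dim V^g\bmod2$.

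A \textsf{transvection place} for $V$ is an odd finite place with two properties. First, $D$ has geometrically integral semistable reduction. Second, inertia acts on the $2$-adic Tate module of $J\times P$ through the powers of a unipotent $\tau$, where $\tau-1$ has rank one and $\tau$ is nontrivial on $V$.

\subsection{Selmer groups}

A superscript $d$ denotes the quadratic twist by $d\in k^\times$.

\begin{prp}\label{twist}
Suppose that $J_0[2]$ and $R$ have transvection places. Suppose also that either $J[2]$ has one, or $\dim\Sel_2(J)$ is odd. Then there is a $d\in k^\times$ such that:
\begin{enumerate}
\item[(i)] $J^d(k)$ has rank one, and $x$ is the Kummer class of one of its points;
\item[(ii)] $D^d$ has a divisor whose norm is linearly equivalent to $h$.
\end{enumerate}
\end{prp}

\begin{proof}
The three modules $V$ are the kernels of three symmetric isogenies: multiplication by $2$ on $J$, the polarization $\lambda\colon P\to P^\vee$ induced from the Jacobian of $D$, and $\mu\colon P^\vee\to P$ with $\mu\lambda=2$. Let $\Sel(V)$ and $\Sel^d(V)$ be the Selmer groups of these isogenies and of their twists. They lie in $H^1(k,V)$ and are defined by self-dual local conditions. Put $x_V=x,0,\bar\eta$ in the three cases.

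At a transvection place the component groups of $J$, $P$ and $P^\vee$ have odd order. So there, as at an odd place of good reduction, every unramified twist has the unramified local condition, both for these isogenies and for multiplication by $2$ on $P$. Fix the transvection places provided by the hypothesis. Let $S$ consist of all the other bad places and those above $2$ and $\infty$. Let $L$ be the maximal multiquadratic extension of $k$ unramified outside $S$.

\smallskip\noindent\emph{Choice of primes.}
For each $V$, choose $g_V\in\mathcal G$ that fixes a branch point, has a one-dimensional fixed space on $V$, and has no fixed vector on the other two modules. In $\mathfrak S_s$ one can use the cycle types $(s-3,2,1)$ and $(s-1,1)$. At a good place $w$ with Frobenius $g_V$ we have $H^1_\nr(k_w,V)\cong\F_2$, and the other two modules have no cohomology. We claim that there are finite sets $Q_V$ of such places, with union $Q$, for which:
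\begin{enumerate}
\item[(a)] localization induces an isomorphism $\Sel(V)/\langle x_V\rangle\to\bigoplus_{w\in Q_V}H^1_\nr(k_w,V)$;
\item[(b)] $\eta$ is trivial at every place of $Q$;
\item[(c)] the product of the Frobenius elements of $Q$ is trivial in $\Gal(L/k)$.
\end{enumerate}

Let $k_1$ be the field cut out by $\mathcal G$. The group $\Gal(\bar k/k_1)$ acts on the extension of $\F_2$ by $P[2]$ defined by $\eta$ through $\Hom(\tilde R,J_0[2])$. Together with the restrictions of the Selmer classes, this gives a $\mathcal G$-equivariant homomorphism from $\Gal(\bar k/k_1)$ to the product of the five groups
\begin{gather*}
\Hom(\Sel(J[2]),J[2]),\qquad\Hom(\Sel(J_0[2]),J_0[2]),\qquad\Hom(\Sel(R)/\langle\bar\eta\rangle,R),\\
\Hom(\tilde R,J_0[2]),\qquad\Gal(Lk_1/k_1).
\end{gather*}
It is onto each of the first three, by absolute simplicity and the values of $H^1(\mathcal G,V)$. The only nonzero proper submodule of the fourth is $\Hom(\tilde R/R,J_0[2])$, which acts trivially on $P[2]$. So the map is onto the fourth by (G2). No two of the five modules share a simple quotient, and hence the map is onto their product.

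Chebotarev's theorem now gives (a) and (b). It also allows us to prescribe the Frobenius elements in $L$, subject to their images in $L\cap k_1$. So (c) can be achieved if each character of $\mathcal G$ that is unramified outside $S$ is trivial on the product. A transvection place for $V$ excludes all characters involving $\epsilon_V$. The only character that may remain is $\epsilon_{J[2]}$. In that case its value is $\#Q_{J[2]}=\dim\Sel_2(J)-1$, which is even. This proves the claim.

\smallskip\noindent\emph{The twisted Selmer groups.}
By (c) and class field theory, there is a $d$ that is a square at all places of $S$ and such that $k(\sqrt d)$ is ramified exactly at $Q$. The local conditions are unchanged outside $Q$. By (a) and Poitou--Tate duality, dropping the conditions at $Q_V$ does not enlarge $\Sel(V)$. Hence $\Sel^d(V)\subseteq\Sel(V)$.

Let $w\in Q_V$, and let $\varphi\colon A\to A'$ be the twisted isogeny with kernel $V$. Over $k_w$ and over its maximal unramified extension, the groups of points of $A$ and $A'$ are products of their $2$-torsion with uniquely $2$-divisible groups. So the local condition consists of the Kummer classes of the points of $A'(k_w)[2]$. Such a class is unramified only if the point lies in $\varphi(A[2])$. This module is zero or is one of the other two, so it has no nonzero $k_w$-point. Thus the twisted local condition meets $H^1_\nr(k_w,V)$ trivially. We conclude that
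\[
\Sel^d(V)=\langle x_V\rangle,\qquad\text{and, by (b),}\qquad\Sel_2(P^d)=\langle\eta\rangle.
\]

\smallskip\noindent\emph{Conclusion.}
The symmetric theta divisor of $J$ gives a rational divisor on $J^d$, so the Cassels--Tate pairing on $\Sha(J^d)$ is alternating. Since this group is finite and $\dim\Sha(J^d)[2]\leq1$, its $2$-torsion is zero. This proves (i).

Suppose that $\eta$ has nonzero image in $\Sha(P^d)$. Then $\Sha(P^d)\{2\}$ is cyclic and nonzero. Since $\Sel^d(J_0[2])=0$, the map $\lambda$ injects it into its dual $\Sha(P^{d\vee})\{2\}$. So the Cassels--Tate pairing of the Jacobian of $D^d$ pulls back to a perfect pairing on this cyclic group. By antisymmetry the group has order two. Therefore $T=[\Pic^1_{D^d}]$ satisfies $\langle T,T\rangle\neq0$.

On the other hand, $D^d$ has a divisor of degree one over each completion. At $S$ this is our hypothesis, at $Q$ there is a rational branch point, and elsewhere the reduction is geometrically integral. Let $g$ be the genus of $D$ and put $c=(g-1)T$. Poonen and Stoll \cite{PS} prove that $\langle T,T\rangle=\langle T,c\rangle$, and that $\langle c,c\rangle=0$ when there are local divisors of degree $g-1$ everywhere. Since $c$ is $0$ or $T$, we get $\langle T,T\rangle=0$, a contradiction.

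So there is a rational divisor class on $D^d$ with norm $h$. It contains a divisor, because the obstruction in $\Br(k)$ is everywhere locally trivial.
\end{proof}

\subsection{Curves on a variety with an involution}

\begin{lem}\label{findD}
Let $W$ be a smooth projective geometrically integral variety with an involution and a rational point $w_0$. Suppose that $H^1(W_{\bar k},\F_2)=0$ and that the fixed locus has a geometrically integral component. Suppose that the Galois image on $J[2]$ is $O(J[2])$.

Then there exist a cover $D\to D_0$ and an equivariant map $D\to W$ with the following properties. The image meets any prescribed dense open set. Some unramified rational point of $D$ maps to $w_0$. With $h$ the image of this point in $D_0$, the assumptions of Section~\ref{ss:twist} hold, and $J_0[2]$ and $R$ have transvection places.
\end{lem}

\begin{proof}
Multiply $W$ by $\PP^5$, with an involution that fixes two disjoint planes. All fixed components now have codimension at least three, and $w_0$ lifts to a point that is not fixed. Blow up one geometrically integral fixed component. In the quotient, take a general complete intersection surface $\Sigma_0$ through the image $h$ of our point. It is smooth, and its preimage $\Sigma$ is a double cover branched along a smooth geometrically integral curve $B_0$. By the Lefschetz theorem, $\Sigma$ has no geometric $H^1$ with coefficients $\F_2$. The same is then true of $\Sigma_0$.

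Let $D_0$ vary among the curves through $h$ in $|2jH-K_{\Sigma_0}|$, where $H$ is ample and $j$ is large, and let $D$ be its preimage. The class $jH$ restricts to a theta characteristic on $D_0$. There are two degenerations in codimension one.

When $D_0$ becomes tangent to $B_0$, the monodromy is a transposition of the branch points and is trivial on $J_0[2]$. These transpositions generate $\mathfrak S_s$. When $D_0$ acquires a node, the monodromy is a transvection of $J_0[2]$ and is trivial on $R$. The corresponding vanishing cycles are conjugate and span $J_0[2]$. They contain a configuration $E_6$, since the linear system unfolds that singularity. By Janssen's theorem \cite{Jss,Bea}, the transvections generate the full symplectic group or a full orthogonal group, and hence generate $O(J_0[2])$.

To check (G2), identify $P[2]$ with $H^1(D_0\setminus B_0,\F_2)$ modulo the class of the cover. Near a member with a node on $B_0$, the pair $(D_0,B_0)$ has the local model $uv=\alpha$, $u+v=\beta$. Take $\beta=1$ and $0<\alpha<1/4$. The vanishing cycle $\delta$ for $\alpha\to0$ is the circle $|u|=\sqrt\alpha$. As $\alpha\to1/4$, the two branch points collide along a real segment that crosses $\delta$ once. So the transvection in $\delta$ moves the class of this segment, which is the centre of the second transvection. The two transvections therefore do not commute on $P[2]$, although they lie in different factors of $\mathcal G$.

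Hilbert irreducibility now gives (G1) and (G2). We may also require the chosen member to meet each of the two discriminant divisors transversally at some large place where $\Gamma$ has good reduction. By the Picard--Lefschetz formula, these are transvection places.
\end{proof}

\section{Vanishing of locally trivial classes}\label{s:vanishing}

Let $(\Gamma,\sigma)$ be as in Proposition~\ref{curve}, and put $C=\pi^{-1}(\Gamma)$. We show that $\omega(\Gamma,\sigma)=0$ in $\M^3(k)$. This will prove Theorem~\ref{lgp}: the class $\omega$ then comes from $H^3(k)$, which is detected at the real places, and $X$ has points at those places.

\subsection{Making the curve general}

\begin{lem}\label{general}
We may assume that the Galois image on $J[2]$ is $O(J[2])$. We may also assume that $\Gamma$ has a regular model with a one-nodal special fibre at some large place where $X$ has good reduction.
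\end{lem}

\begin{proof}
Since $C$ splits $\sigma$, the class $\sigma$ is the boundary of a torsor under $\pi_*\G_m/\G_m$ on $\Gamma$. Consider all pairs consisting of such a torsor and a plane curve of the same degree that is transversal to $B$ and has at most a node. Since $\Pic\Gamma\to\Pic C$ is injective, these torsors have no automorphisms. The pairs form a smooth algebraic space over the space of curves, with geometric fibres $\Pic C/\Pic\Gamma$. Each fibre has two components, distinguished by the parity of the degree. The universal curve carries a Brauer class that is split by $\sqrt f$.

The monodromy of plane curves of odd degree on $J[2]$ is $O(J[2])$ \cite{Bea}. By Bertini's theorem, there is a smooth affine curve $Z$ mapping to our space that passes through the given point $z_0$, has this full monodromy, and crosses the nodal locus transversally at a point $z_1$. Spread out the family and its Brauer class over some $\cO_S$.

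Choose a function $g$ on the completion of $Z$ whose only pole is $z_0$, of large odd order. We require $g$ to vanish at the points at infinity, and to be nonzero and unramified at $z_1$. Enlarge $S$ so that $g$ spreads out to a finite map. Let $t\in\cO_S$ be very small at every place of $S$ except one complex place. By Hilbert irreducibility, we can arrange that $1+tg=0$ is a closed point $z$ at which the Galois image is $O(J[2])$. One more congruence on $t$ makes $z$ meet $z_1$ transversally at a large place.

The point $z$ is integral outside $S$, and its conjugates are close to $z_0$ at the noncomplex places of $S$. So the Brauer class at $z$ is everywhere locally trivial. By Lemma~\ref{special} and (R2), the corestriction of $\omega(z)$ is an odd multiple of $\omega(z_0)$. Replace $k$ by $k(z)$ and $z_0$ by $z$.
\end{proof}

The Galois image is preserved by odd extensions that are linearly disjoint from $k(J[2])$. Such an extension also has a place with odd ramification index above the nodal place, where inertia still acts on $J[2]$ by a transvection. Using a general line section, we may assume that $\Gamma$ has a rational point $\gamma$.

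\subsection{Two splittings}

Represent $\sigma$ by a $\mu_2$-gerbe on $\Gamma$. There is a twisted line bundle $\cN_1$ on $C$, and its norm is an ordinary line bundle on $\Gamma$. Changing the gerbe by the first Chern class of a line bundle changes this norm by the same line bundle, up to sign. We can therefore arrange that the gerbe is geometrically trivial and that
\begin{equation}\label{N1}
\operatorname{Nm}(\cN_1)=\cO(\varepsilon\gamma),\qquad\varepsilon\in\{0,1\}.
\end{equation}
As $\sigma(\gamma)=0$, the gerbe is then given by a class $x\in\Sel_2(J)$. Its twisted line bundles of degree zero form the $2$-covering of $J$ attached to $x$. If $x$ is the Kummer class of a point of $J(k)$, then $\sigma=0$ and we are done. So we assume that $x\neq0$.

Choose a line in $\PP^2$ whose preimage $D$ has a divisor of degree one over every completion. To do so, approximate lines through local points at the bad places. At all other places, avoid the finitely many lines that are everywhere tangent to $B$, so that the reduction is geometrically integral. This is possible by strong approximation off codimension two. We can also impose (G1), good reduction at the nodal place of $\Gamma$, and a transvection place for $R$.

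Proposition~\ref{twist} gives a $d$, which we may assume is not a square. Put $K=k(\sqrt d)$. By part (i), the twist by $d$ of the $2$-covering has a rational point. This means that there is a twisted line bundle $\cN_2$ on $\Gamma_K$ with
\begin{equation}\label{N2}
\operatorname{Nm}_{K/k}(\cN_2)=\cO.
\end{equation}
By part (ii) and Hilbert irreducibility, after an odd extension disjoint from $k(J[2])$ there is a vector
\begin{equation}\label{p0}
p_0\in k^3\quad\text{with}\quad f(p_0)\in d\,k^{\times2}.
\end{equation}

Finally, we arrange that $\dim\Sel_2(J)$ is odd. Applying Proposition~\ref{twist} again over the present field, we find $d'$ with $\rk J^{d'}(k)=1$. If $d'$ is not a square, choose an $\mathfrak S_3$-extension $F/k$ containing $K'=k(\sqrt{d'})$, in which all places of $K'$ above $3$ and all bad places of $J$ split completely. Let $k'$ be a cubic subfield. T.~and V.~Dokchitser \cite[\S4]{DD} prove that
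\[
\rk J(K')+\rk J(k')-\rk J(k)\equiv\operatorname{ord}_3\bigl(c(F)/c(K')\bigr)\pmod2,
\]
where $c$ is the product of the local Tamagawa factors. The right side is even by our splitting conditions, so $J(k')$ has odd rank. The Galois image is unchanged over $k'$, since $O(J[2])$ has no subgroup of index three. Replace $k$ by $k'$. Since the Cassels--Tate pairing is alternating and $J(k)[2]=0$, the dimension of $\Sel_2(J)$ is now odd. Properties \eqref{N1}--\eqref{p0} persist.

\subsection{A family of curves in $\Gamma\times\Gamma$}

Fix a large odd integer $j$, and put $L=\cO_\Gamma(j\gamma)$ and $\Lambda=L(1)$. Let
\[
U\subset|L\boxtimes L|\times H^0(\Gamma^2,\Lambda\boxtimes\Lambda)^3
\]
be the open set of pairs $(E,\mathbf s)$ for which $E$ is smooth and $f(\mathbf s)$ has simple zeros on $E$. Let $\tilde E\to E$ be the double cover $y^2=f(\mathbf s)$.

On $\Gamma^2$ we use the sum of the two pullbacks of our gerbe. Its Brauer class is $\sigma_1+\sigma_2$, where $\sigma_i=\mathrm{pr}_i^*\sigma$. Given a twisted line bundle $\cN$ on $\tilde E$, take its norm to $E$ and push the resulting divisor class forward to the two factors. This defines $\nu(\cN)\in(\Pic\Gamma)^2$.

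Fix a sufficiently positive twisted vector bundle $\cV$ on $\Gamma$. Let $Y$ be the variety of triples $(E,\mathbf s,\cN)$, where $(E,\mathbf s)\in U$ and $\cN$ is a rank one subsheaf of the pullback of $\cV\boxtimes\cV$ to $\tilde E$, such that
\[
\nu(\cN)=(L^\varepsilon,L^\varepsilon).
\]
The maps $H_1(\tilde E,\Z)\to H_1(E,\Z)\to H_1(\Gamma^2,\Z)$ are surjective, so the kernel of $\operatorname{Jac}(\tilde E)\to J^2$ is an abelian scheme over $U$. The variety $Y$ is a Severi--Brauer bundle over a torsor under this abelian scheme. In particular, it is smooth and geometrically integral. The exchange of the factors of $\Gamma^2$ acts on $Y$. Let $W$ be a smooth projective equivariant compactification.

Each point of $Y$ gives an admissible triple $(E,\mathbf s,\sigma_1+\sigma_2)$. The resulting class $\omega_Y\in\M^3(k(Y))$ dies over the function field of the $2$-covering $x$. By Lemma~\ref{regular}, it has no residues on $W$.

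\begin{lem}\label{start}
There is a point $w_0\in W(k)$ with $\omega_Y(w_0)=\omega(\Gamma,\sigma)$.
\end{lem}

\begin{proof}
Let $\Delta\in|L|$ be reduced, with equation $\theta$. Let $\alpha$ be a section of $\Lambda$ with no zero on $\Delta$. Let $\mathbf x$ be the vector of coordinates on $\Gamma\subset\PP^2$, and let $l$ be a nonzero linear form. Put
\[
E_0=(\Gamma\times\Delta)\cup(\Delta\times\Gamma),\qquad
\mathbf s_0=(\theta\mathbf x)\boxtimes\alpha+p_0\cdot\alpha\boxtimes(\theta l).
\]
The double cover $\tilde E_0$ is reduced. By \eqref{p0}, its normalization is $(C\times\Delta)\sqcup(\Delta\times\Gamma_K)$.

Since $\sigma$ is locally trivial, it vanishes at every closed point of $\Gamma$. So $\cN_1$ and $\cN_2$ define a twisted line bundle on the normalization. There is also a twisted line bundle on the conductor subscheme of $\tilde E_0$. On the finite preimage of the conductor these two are isomorphic, so they glue to a twisted line bundle $\cN_0$ on $\tilde E_0$. By \eqref{N1} and \eqref{N2}, its norm gives the zero-cycle class $\varepsilon(\gamma\times\Delta)$. Both projections of this class are $L^\varepsilon$.

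Let $O$ be the henselization of $\A^1_k$ at the origin. Deform $(E_0,\mathbf s_0)$ over $O$ so that the generic fibre lies in $U$. Twisted line bundles on curves are unobstructed, so $\cN_0$ lifts. Pullback from $\Gamma^2$ followed by $\nu$ is an isogeny of $J^2$, and the kernel of $J(O)\to J(k)$ is divisible. So we can adjust the lift to have $\nu=(L^\varepsilon,L^\varepsilon)$. Embedding it generically in $\cV\boxtimes\cV$ gives a point of $Y$ over the fraction field of $O$. Let $w_0\in W(k)$ be its specialization.

We compute $\omega_Y(w_0)$ by Lemma~\ref{special}, after resolving the total space and the map $\mathbf s$. The exceptional curves lie over closed points of $\Gamma^2$, so the Brauer class is zero on them. The curve $\Delta\times\Gamma$ is contracted in $\PP^2$. The curve $\Gamma\times\Delta$ contributes $j\,\omega(\Gamma,\sigma)$, and $j$ is odd.
\end{proof}

\begin{lem}\label{fixed}
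The fixed locus of $W$ has a geometrically integral component.
\end{lem}

\begin{proof}
It suffices to find a fixed point of $Y$ over a regular extension $F/k$. Take $F$ to be pseudo-algebraically closed, so that every geometrically integral $F$-variety has a rational point. There is then a twisted line bundle $\mathcal T$ on $\Gamma_F$.

The symmetric sections of $L\boxtimes L$ and $\Lambda\boxtimes\Lambda$ are the sections of very ample bundles on $\operatorname{Sym}^2\Gamma$, so a general symmetric pair $(E,\mathbf s)$ lies in $U$. Such pairs, together with a point $p\in\tilde E$ above the diagonal, form a geometrically integral variety. Choose an $F$-point of it. The exchange $g$ acts on $\tilde E$ and fixes $p$.

For $c\in\{0,1\}$ and a divisor $\mathfrak d$ on $\tilde E$, consider the equivariant bundle
\[
\cN=(\mathcal T\boxtimes\mathcal T)(cp+\mathfrak d+g\mathfrak d).
\]
The two components of $\nu(\cN)$ are equal. The map $\mathrm{pr}_{1*}+\mathrm{pr}_{2*}\colon\operatorname{Jac}(\tilde E)\to J$ is surjective with connected kernel, so we can choose $c$ and $\mathfrak d$ to make both components $L^\varepsilon$. An eigenvector of $g$ in $\Hom(\cN,\cV\boxtimes\cV)$ gives a fixed point.
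\end{proof}

\begin{lem}\label{H1}
We have $H^1(W_{\bar k},\F_2)=0$.
\end{lem}

\begin{proof}
We work over $\mathbb C$ with coefficients $\F_2$. The first cohomology of a fibre of $Y\to U$ is $H^1(\tilde E)/H^1(\Gamma^2)$. We first show that it has no monodromy invariants.

Fix $E$ and vary $\mathbf s$. Outside codimension two in this vector space, $\tilde E$ has at most one node. Let $\beta\in H^1(\tilde E)$ be invariant modulo $H^1(E)$. Each vanishing cycle $\delta$ lifts an arc between two branch points. It has odd intersection with the lift of another such arc, whereas $H^1(E)$ is orthogonal to all these lifts. So $\delta\notin H^1(E)$, and the Picard--Lefschetz formula gives $\beta(\delta)=0$.

Thus $\beta$ is invariant and extends over the nodal fibres. The base is $2$-connected, so $\beta$ extends to the total space. Up to codimension two, the total space is a bundle over $E$ whose fibre is homotopy equivalent to the punctured cone over $X$. This cone has no $H^1$, since $X$ is simply connected and $\cO_X(1)$ is primitive. Therefore $\beta\in H^1(E)$.

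Now let $E$ vary in the affine cone over $|L\boxtimes L|$. A cuspidal member gives vanishing cycles with odd intersection, and the total space has the same $H^1$ as $\Gamma^2$. The same argument shows that $H^1(E)/H^1(\Gamma^2)$ has no invariants.

Consequently, a class in $H^1(W)$ is pulled back from a class on $U$. Consider the strict henselization of the parameter space at the generic point of a boundary divisor of $U$. Over it the curve $\tilde E$ has a section through its smooth locus, and hence twisted line bundles of every degree. The value of $\nu$ can be adjusted by pullbacks from $\Gamma^2$. So $Y$ has a point over the fraction field, and this point extends to $W$. The class on $U$ is therefore unramified along each boundary divisor. The parameter space is simply connected, so the class is zero.
\end{proof}

\subsection{Proof of Theorem~\ref{lgp}}

By Lemmas~\ref{start}--\ref{H1}, we can apply Lemma~\ref{findD} to $(W,w_0)$. We obtain $D\to D_0$, a point $h\in D_0(k)$, and an equivariant map $D\to W$ that meets $Y$.

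The Azumaya algebra $\mathcal End(\cV)\boxtimes\mathcal End(\cV)$ represents $\sigma_1+\sigma_2$ and is equivariant. So the family $(E,\mathbf s,\sigma_1+\sigma_2)$, with its splitting on $\tilde E$, descends to a family of admissible triples over a dense open subset of $D_0$. Let $\omega_0\in\M^3(k(D_0))$ be its class. The descended algebra is trivial once $\sigma$ is split, so $\omega_0$ has no residues on $D_0$ by Lemma~\ref{regular}. By Lemma~\ref{start},
\[
\omega_0(h)=\omega(\Gamma,\sigma).
\]

Since $\dim\Sel_2(J)$ is odd, Proposition~\ref{twist} applies. It gives $e\in k^\times$ such that $k(\sqrt e)$ splits $\sigma$, and such that $h$ is linearly equivalent to the norm of a divisor $\mathfrak z$ on $D^e$. If $e$ is a square, then $\sigma=0$. Otherwise, move $\mathfrak z$ so that it lies over our open set.

At a point of $D^e$, the descended curve lies in the twist of $\Gamma^2$ by $e$, which is the Weil restriction of $\Gamma$ from $k(\sqrt e)$. Its Brauer class is pulled back from the corestriction of $\sigma_{k(\sqrt e)}$, and so is zero. Thus $\omega_0$ vanishes on the norm of $\mathfrak z$. By (R2), $\omega_0(h)=0$. \qed

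\section{Application: zero-cycles on K3 surfaces}\label{s:K3}

Let $X$ be as in Theorem~\ref{main}. Write $A_0$ for the Chow group of zero-cycles of degree zero, and let $w=\pi^*(\mathrm{point})$, a cycle of degree two.

\subsection{Set-up}

For a field $F\supseteq k$, let $\mathbf H(F)=H^4_{\text{\'et}}(X_F,\Z_{(2)}(2))$ be \'etale motivic cohomology. There is an exact sequence \cite{Kahn}
\begin{equation}\label{kahn}
0\to\CH_0(X_F)\otimes\Z_{(2)}\to\mathbf H(F)\to H^3_\nr(X_F,\Q_2/\Z_2(2))\to0.
\end{equation}
We use continuous cohomology with coefficients $\Z_2$, and we tensor it with $\Q$ to define coefficients $\Q_2$. The maps $\Z_{(2)}(2)\to\Q(2)$ and $\Z_2(2)\to\Q_2(2)$ have the same cone. Comparing them gives an exact sequence
\begin{equation}\label{MV}
H^3(X_F,\Q_2(2))\to\mathbf H(F)\to\CH_0(X_F)_\Q\oplus H^4(X_F,\Z_2(2))\to H^4(X_F,\Q_2(2)).
\end{equation}
We will construct an element of $\mathbf H(k)$ of degree one that is algebraic at every place. This needs three lemmas.

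\subsection{Local lemmas}

\begin{lem}\label{divisible}
For every place $v$, the group $A_0(X_v)/\mathrm{torsion}$ is $2$-divisible.
\end{lem}

\begin{proof}
The group $A_0$ is generated by the groups $\Pic^0$ of curves, so the claim is clear unless $K=k_v$ is a finite extension of $\Q_2$. In that case it suffices to show that every homomorphism $\chi\colon A_0(X_K)\to\Z_2$ is zero. Composing with a norm, we may enlarge $K$. Choose affine coordinates whose axes are transversal to $B$, such that the origin has an unramified preimage $o\in X(K)$.

For a smooth projective curve $C\to X_K$, the group $\Pic^0(C)$ is a compact $2$-adic Lie group. So $\chi$ is given on it by $\operatorname{Tr}_{K/\Q_2}\int\theta_C$ for a unique regular $1$-form $\theta_C$. If $C$ is the normalized preimage of a line or a parabola with affine parameter $u$, then $\theta_C=p(u)\,du/y$ for a polynomial $p$ of bounded degree.

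Near $o$, put $F(x_1,x_2)=\chi(x-o)$. Along the vertical lines we have
\[
F(x_1,x_2)-F(x_1,0)=\operatorname{Tr}\int_0^{x_2}p_{x_1}(u)\,du/y.
\]
Evaluation at finitely many suitable small values $x_2=u_i$ gives a system of $\Q_2$-linear equations for $p_{x_1}$ that is invertible for all small $x_1$. Each $F(x_1,u_i)$ is $\Q_2$-analytic in $x_1$, being an integral along a horizontal line. Hence $p_{x_1}$ and $F$ are $\Q_2$-analytic.

Expand $F$ as a power series in the conjugates of $x_1$ and $x_2$. Let $\Phi(x_1,x_2)$ be the part that involves only the identity embedding of $K$. Then $d\Phi$ restricts to $\theta_C$ on every curve through $o$. Restricting to the lines $x_2=cx_1$ and to the parabolas $x_2=cx_1^2$ shows that
\[
y(x_1\partial_1+x_2\partial_2)\Phi\qquad\text{and}\qquad y(x_1\partial_1+2x_2\partial_2)\Phi
\]
are polynomials. So $d\Phi$ is a rational $1$-form on $X$. Its restriction to a general very ample curve through $o$ is regular, so it has no poles. Since $H^0(X,\Omega^1)=0$, it is zero. Every zero-cycle lies on a smooth irreducible curve through $o$, and therefore $\chi=0$.
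\end{proof}

\begin{lem}\label{good}
If $v$ is an odd place of good reduction, then $H^3_\nr(X_v,\Q_2/\Z_2(2))$ is finite.
\end{lem}

\begin{proof}
The residue along the special fibre lies in the $2$-primary Brauer group of the reduction. This group is finite by the Tate conjecture for K3 surfaces in odd characteristic \cite{MP}. The kernel of the residue consists of the classes that are unramified on the smooth model $\cX_v$. Saito and Sato \cite{SS} prove that $\CH_1(\cX_v)/2^n\to H^4(\cX_v,\mu_{2^n}^{\otimes2})$ is injective. By the coniveau spectral sequence, our kernel is therefore a quotient of $H^3(\cX_v,\Q_2/\Z_2(2))$. That group is finite by proper base change and the Weil conjectures.
\end{proof}

\subsection{The role of the Picard rank}

A K3 surface of odd Picard rank acquires extra divisor classes in its reductions. This has been used to study Brauer classes in \cite{FHV}, and extra classes of this kind underlie Flach's work on Selmer groups \cite{Fla}. For us the relevant consequence is the following. Put $\mathsf V=H^2(X_{\bar k},\Q_2)$, and let $S$ be a finite set of places containing the bad places and those above $2$ and $\infty$.

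\begin{lem}\label{cheb}
There is a finite set $S'\supseteq S$ such that
\[
H^2(\cO_{S'},\mathsf V(2))\to\bigoplus_{v\in S'}H^2(k_v,\mathsf V(2))
\]
is injective and
\[
H^1(\cO_{S'},\mathsf V(2))\to\bigoplus_{v\in S}H^1(k_v,\mathsf V(2))
\]
is surjective.
\end{lem}

\begin{proof}
By Poitou--Tate duality, both statements hold if no nonzero class in $H^1(\cO_S,\mathsf V(1))$ is trivial at all places of $S'\setminus S$. This space is finite-dimensional. So it suffices to show that each nonzero class $c$ is nontrivial at some place outside $S$. On the N\'eron--Severi part of $\mathsf V(1)$ this follows directly from Chebotarev's theorem. Suppose then that $c$ has values in the transcendental part $T$.

The dimension of $T$ is odd. By Zarhin's theorem and the Mumford--Tate conjecture for K3 surfaces \cite{Zar,And}, $T\otimes\bar\Q_2$ is a sum of quadratic spaces $T_i$ of odd dimension at least three, and the Lie algebra of the Galois image becomes $\bigoplus\mathfrak{so}(T_i)$. This Lie algebra is semisimple, so $c$ does not come from the Galois image. The values of $c$ on the kernel of the action therefore span a nonzero subrepresentation $T'$.

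A general $g$ in the identity component fixes exactly a line in each $T_i$, so $T'\not\subseteq(g-1)T$. Multiplying $g$ by an element of the kernel, we get $c(g)\notin(g-1)T$. This is an open condition near $g$, because $g-1$ has maximal rank. So it holds for some Frobenius element.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

If $X$ contains a curve of odd degree, then it has a zero-cycle of odd degree, and hence one of degree one. This cannot happen in Picard rank one. We may thus assume that Theorem~\ref{lgp} applies. Enlarge $S$ as above, and take $S'$ from Lemma~\ref{cheb}. The group $\Br(X)/\Br(k)$ is finite \cite{SZ}, so we may increase $n$ until $2^n$ kills its $2$-primary part.

By Lemma~\ref{divisible}, we can write $2z_v-w$ as $2^{n+1}u_v$ plus a torsion class, with $u_v\in A_0(X_v)$. Replace $z_v$ by $z_v-2^nu_v$. This preserves orthogonality and the classes modulo $2^n$. Now $z_v=w/2$ in $\CH_0(X_v)_\Q$.

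Let $\cX$ be the smooth model over $\cO_{S'}$. Arithmetic duality \cite{Saito} gives exact sequences of finite groups
\[
H^4(\cX,\mu_{2^i}^{\otimes2})\to\bigoplus_{v\in S'}H^4(X_v,\mu_{2^i}^{\otimes2})\to\Hom\bigl(H^2(\cX,\mu_{2^i}),\Q/\Z\bigr),
\]
where the groups at infinite places are taken in the modified sense of Tate. Brauer classes on $\cX$ pair trivially with local cycles outside $S'$. So orthogonality gives, in the limit, a class $\hat\xi\in H^4(\cX,\Z_2(2))$ that restricts to the class of $z_v$ for each $v\in S'$. At the infinite places the equality holds without modification, since the difference is a norm from $\mathbb C$ of degree zero. It also holds for $v\notin S'$, since $H^4(\cX_v,\Z_2(2))$ is detected by the degree.

Rationally, $\hat\xi-w/2$ has degree zero and is locally trivial. It vanishes by the first part of Lemma~\ref{cheb}. By \eqref{MV}, the pair $(w/2,\hat\xi)$ comes from some $\xi\in\mathbf H(k)$. For every $v$, the difference $\xi_v-z_v$ then comes from
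\[
H^3(X_v,\Q_2(2))=H^1(k_v,\mathsf V(2)).
\]
By the second part of Lemma~\ref{cheb}, we can change $\xi$ by a class from $H^3(\cX,\Q_2(2))$ so that $\xi_v=z_v$ for all $v\in S$. For $v\notin S$, the difference $\xi_v-z_v$ lies in a divisible subgroup. Its image in the finite group of Lemma~\ref{good} is therefore zero.

The image of $\xi$ in $H^3_\nr(X,\Q_2/\Z_2(2))$ is thus everywhere locally trivial, and it vanishes by Theorem~\ref{lgp}. By \eqref{kahn}, $\xi$ lies in $\CH_0(X)\otimes\Z_{(2)}$. It has degree one, and it equals $z_v$ for $v\in S$. Choose an integer $c\equiv1\bmod2^{n+1}$ that clears its denominator. Then
\[
z=c\,\xi-\frac{c-1}2\,w
\]
is the required zero-cycle. \qed

\subsection{What remains open?}

The parity of the Picard rank entered only through Lemma~\ref{cheb}. The existence statement of Theorem~\ref{main} therefore holds in even rank whenever the conclusion of that lemma does, but we have not proved this in general. Our approximation statement is limited to the prime $2$, and the construction of Section~\ref{s:forms} uses the double plane structure in an essential way. Finally, the proof passes to odd extensions many times, so it does not settle Skorobogatov's conjecture on rational points.

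\begin{thebibliography}{MSTV}\small
\bibitem[And]{And} Y. Andr\'e, On the Shafarevich and Tate conjectures for hyperk\"ahler varieties, Math. Ann. 305 (1996).
\bibitem[AEJ]{AEJ} J. Arason, R. Elman, B. Jacob, Fields of cohomological 2-dimension three, Math. Ann. 274 (1986).
\bibitem[BW]{BW} P. Balmer, C. Walter, A Gersten--Witt spectral sequence for regular schemes, Ann. Sci. \'ENS 35 (2002).
\bibitem[Bea]{Bea} A. Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, Lecture Notes in Math. 1194 (1986).
\bibitem[BV]{BV} J. Berg, A. V\'arilly-Alvarado, Odd order obstructions to the Hasse principle on general K3 surfaces, Math. Comp. 89 (2020).
\bibitem[Br\"o]{Bro} L. Br\"ocker, Zur Theorie der quadratischen Formen \"uber formal reellen K\"orpern, Math. Ann. 210 (1974).
\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, L'arithm\'etique du groupe de Chow des z\'ero-cycles, J. Th\'eor. Nombres Bordeaux 7 (1995).
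\bibitem[CTK]{CTK} J.-L. Colliot-Th\'el\`ene, B. Kahn, Cycles de codimension 2 et $H^3$ non ramifi\'e pour les vari\'et\'es sur les corps finis, J. K-Theory 11 (2013).
\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, On the Chow groups of certain rational surfaces, Duke Math. J. 48 (1981).
\bibitem[CScS]{CScS} J.-L. Colliot-Th\'el\`ene, F. Scavia, A. Skorobogatov, Zero-cycles on surfaces dominated by products of hyperelliptic curves, arXiv:2607.18906.
\bibitem[CSS]{CSS} J.-L. Colliot-Th\'el\`ene, A. Skorobogatov, P. Swinnerton-Dyer, Hasse principle for pencils of curves of genus one whose Jacobians have rational 2-division points, Invent. Math. 134 (1998).
\bibitem[DD]{DD} T. Dokchitser, V. Dokchitser, On the Birch--Swinnerton-Dyer quotients modulo squares, Ann. of Math. 172 (2010).
\bibitem[Eke]{Eke} T. Ekedahl, An infinite version of the Chinese remainder theorem, Comment. Math. Univ. St. Paul. 40 (1991).
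\bibitem[Fla]{Fla} M. Flach, A finiteness theorem for the symmetric square of an elliptic curve, Invent. Math. 109 (1992).
\bibitem[FHV]{FHV} S. Frei, B. Hassett, A. V\'arilly-Alvarado, Reduction of Brauer classes on K3 surfaces, rationality and derived equivalence, J. reine angew. Math. 792 (2022).
\bibitem[vG]{vG} B. van Geemen, Some remarks on Brauer groups of K3 surfaces, Adv. Math. 197 (2005).
\bibitem[HS]{HS} Y. Harpaz, A. Skorobogatov, Hasse principle for Kummer varieties, Algebra Number Theory 10 (2016).
\bibitem[HW]{HW} Y. Harpaz, O. Wittenberg, On the fibration method for zero-cycles and rational points, Ann. of Math. 183 (2016).
\bibitem[HV]{HV} B. Hassett, A. V\'arilly-Alvarado, Failure of the Hasse principle on general K3 surfaces, J. Inst. Math. Jussieu 12 (2013).
\bibitem[HVV]{HVV} B. Hassett, A. V\'arilly-Alvarado, P. Varilly, Transcendental obstructions to weak approximation on general K3 surfaces, Adv. Math. 228 (2011).
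\bibitem[Ier]{Ier} E. Ieronymou, The Brauer--Manin obstruction for zero-cycles on K3 surfaces, arXiv:1804.03908.
\bibitem[Jan]{Jan} U. Jannsen, Hasse principles for higher-dimensional fields, Ann. of Math. 183 (2016).
\bibitem[Jss]{Jss} W. Janssen, Skew-symmetric vanishing lattices and their monodromy groups, Math. Ann. 266 (1983).
\bibitem[Kah]{Kahn} B. Kahn, Classes de cycles motiviques \'etales, Algebra Number Theory 6 (2012).
\bibitem[Kat]{Kato} K. Kato, A Hasse principle for two dimensional global fields, J. reine angew. Math. 366 (1986).
\bibitem[KS]{KS} K. Kato, S. Saito, Global class field theory of arithmetic schemes, Contemp. Math. 55 (1986).
\bibitem[KeS]{KeS} M. Kerz, S. Saito, Cohomological Hasse principle and motivic cohomology for arithmetic schemes, Publ. Math. IH\'ES 115 (2012).
\bibitem[Lic]{Lic} S. Lichtenbaum, Duality theorems for curves over $p$-adic fields, Invent. Math. 7 (1969).
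\bibitem[MP]{MP} K. Madapusi Pera, The Tate conjecture for K3 surfaces in odd characteristic, Invent. Math. 201 (2015).
\bibitem[MR]{MR} B. Mazur, K. Rubin, Ranks of twists of elliptic curves and Hilbert's tenth problem, Invent. Math. 181 (2010).
\bibitem[MSTV]{MSTV} K. McKinnie, J. Sawon, S. Tanimoto, A. V\'arilly-Alvarado, Brauer groups on K3 surfaces and arithmetic applications, Progr. Math. 320 (2017).
\bibitem[Mer]{Mer} A. Merkurjev, Unramified elements in cycle modules, J. London Math. Soc. 78 (2008).
\bibitem[Mor]{Mor} A. Morgan, Hasse principle for Kummer varieties in the case of generic 2-torsion, Proc. London Math. Soc. (2025).
\bibitem[Pol]{Pol} H. Pollatsek, First cohomology groups of some linear groups over fields of characteristic two, Illinois J. Math. 15 (1971).
\bibitem[PS]{PS} B. Poonen, M. Stoll, The Cassels--Tate pairing on polarized abelian varieties, Ann. of Math. 150 (1999).
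\bibitem[Ros]{Rost} M. Rost, Chow groups with coefficients, Doc. Math. 1 (1996).
\bibitem[Sai]{Saito} S. Saito, Some observations on motivic cohomology of arithmetic schemes, Invent. Math. 98 (1989).
\bibitem[SS]{SS} S. Saito, K. Sato, A finiteness theorem for zero-cycles over $p$-adic fields, Ann. of Math. 172 (2010).
\bibitem[Sal]{Sal} P. Salberger, Zero-cycles on rational surfaces over number fields, Invent. Math. 91 (1988).
\bibitem[SSD]{SSD} A. Skorobogatov, P. Swinnerton-Dyer, 2-descent on elliptic curves and rational points on certain Kummer surfaces, Adv. Math. 198 (2005).
\bibitem[SZ]{SZ} A. Skorobogatov, Yu. Zarhin, A finiteness theorem for the Brauer group of abelian varieties and K3 surfaces, J. Algebraic Geom. 17 (2008).
\bibitem[Zar]{Zar} Yu. Zarhin, Hodge groups of K3 surfaces, J. reine angew. Math. 341 (1983).
\end{thebibliography}

\end{document}
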